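\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathsf{E}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Bad}{\operatorname{Bad}}

\title{Groupcasting over the Deterministic Broadcast Channel: From the Diamond Message Set to a Dichotomy for All Message Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Groupcasting over the $K$-receiver deterministic broadcast channel (BC) is studied for arbitrary message sets. A single-letter capacity region is known in two cases: when no message is shared by two receivers that each want only some of the messages, and when at most two receivers want anything. We prove that there are no further cases. For every other message set, no algorithm can approximate the capacity region of a given finite deterministic BC, even to within a fixed number of bits. This holds already for three receivers with two degraded messages, and for the diamond message set with any $K\ge3$. We deduce that the inner bound of Salman and Varanasi, based on rate-splitting, superposition coding and binning, is not tight for deterministic channels, which answers their question. Its gap to capacity is unbounded, as is that of each of its finite-letter extensions. The proof constructs noiseless channels on which every nearly optimal code determines a finite family of permutations that nearly passes a prescribed local test. Whether such families exist is undecidable by the theorem of Bowen, Chapman, Lubotzky and Vidick.
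\end{abstract}

\section{Introduction}

In groupcasting over a $K$-receiver broadcast channel (BC), each of several independent messages is wanted by its own subset of the receivers. Romero and Varanasi \cite{RV} gave a general inner bound for this problem and tested it on the combination network, where each receiver sees some of the components of the input. Salman and Varanasi \cite{SV} used the same top-down approach to find the capacity region of the combination network for the four-message diamond message set. They also strengthened their inner bound with binning. They asked whether the stronger bound is tight for all deterministic BCs, in which each output is an arbitrary function of the input.

The deterministic BC is a natural place to ask this, since its private-message capacity region is known for any number of receivers \cite{Marton,Pinsker}. Receivers that want every message can be added \cite{KRV}, and Han \cite{Han} solved the two-receiver case with a common message; see \cite{QCP} for a recent combinatorial treatment. Results for other message sets have used further structure, such as linearity \cite{PDT}, the combination network \cite{BPD,SV}, or an ordering of the receivers \cite{NE}. To our knowledge the general deterministic BC was unsolved even for three receivers and two degraded messages.

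Other work has found limits to such characterizations. Marton's inner bound for noisy two-receiver channels \cite{HLL} and the Zhang--Berger region for two descriptions \cite{ZBnew} were recently shown not to be tight. These results exclude particular formulas. Exact solvability in network coding is undecidable \cite{Li,KY}, but there the number of terminals grows with the instance, and approximation is not excluded.

We settle the question of \cite{SV} by classifying all message sets. Say that a message set has a \emph{fork} if two receivers want a common message and some third receiver's demand is contained in neither of theirs. Without a fork, one of the two classical results applies. With a fork, we show that the capacity region of the deterministic BC cannot be approximated to within any constant. Thus neither the inner bound of \cite{SV} nor any computable replacement for it is tight for the diamond message set.

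Our source of undecidability is the theorem on subgroup tests that refuted the Aldous--Lyons conjecture \cite{BCLV,BCV}, which builds on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY}. The main work is a rigidity theorem that extracts permutations from an arbitrary good code. It concerns a trade-off between the entropy of one output and the dependence between two others, of the kind found in the multiple-access diamond network \cite{BK}. The proof borrows several ideas: random functions as two-source extractors \cite{CG}, the restoration of blockwise density from lifting theorems \cite{GPW}, and dictatorship testing \cite{BLR,PRS}. Its central inequality was suggested by Kneser-type theorems for products of linear codes \cite{MZ}.

Section \ref{sec:model} fixes the notation and the model. Section \ref{sec:results} states the dichotomy and proves it from the rigidity theorem. Section \ref{sec:binning} treats the inner bound with binning, and Section \ref{sec:conc} concludes. The appendices contain a coding lemma, the construction of the hash functions we use, and the proof of the rigidity theorem.

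\section{Notation and System Model}\label{sec:model}

\subsection{Message Sets}

A \emph{message set} $\E$ is a nonempty collection of nonempty subsets of $[1:K]$. The message $M_S$, of rate $R_S$, is wanted by the receivers in $S\in\E$. We abbreviate $\{1,2\}$ to $12$, and so on. The \emph{demand} of receiver $i$ is $\W_i=\{S\in\E:i\in S\}$. We write $\W_J=\bigcup_{i\in J}\W_i$ and $R_{\W}=\sum_{S\in\W}R_S$.

Receiver $i$ is \emph{active} if $\W_i\ne\emptyset$, \emph{full} if $\W_i=\E$, and \emph{selective} if it is active but not full. We call $\E$ a \emph{star} if every message is wanted by at most one selective receiver. A \emph{fork} is a triple of receivers $(p,q,r)$ with $p\ne q$ and
\begin{equation}\label{eq:fork}
\W_p\cap\W_q\ne\emptyset,\qquad \W_r\not\subseteq\W_p,\qquad \W_r\not\subseteq\W_q .
\end{equation}

\begin{lemma}\label{lem:fork}
A message set has no fork if and only if it is a star or has at most two active receivers.
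\end{lemma}
\begin{IEEEproof}
The three receivers of a fork are distinct and active, and the first two are selective and share a message. This gives one direction.

Conversely, suppose that selective receivers $p\ne q$ share a message and that a third receiver $r$ is active. If no triple $(p,q,i)$ is a fork, every demand lies in $\W_p$ or in $\W_q$. Then $\W_p\cup\W_q=\E$, so $\W_p$ and $\W_q$ are incomparable. If, say, $\W_r\subseteq\W_p$, then $(p,r,q)$ is a fork.
\end{IEEEproof}

\subsection{System Model}

A deterministic BC has a finite input alphabet $\mathcal X$, and each output $Y_i\in\mathcal Y_i$ is a function of the input $X$. The channel is specified by the tables of these functions. Messages are independent and uniform. The capacity region is the closure of the set of rate tuples achievable with vanishing average error probability. Logarithms are to base 2.

We say that the capacity region for $\E$ is \emph{computable} if some algorithm, given a deterministic BC and a rational $\epsilon>0$, outputs a finite set of rational points within Hausdorff distance $\epsilon$ of the capacity region.

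\subsection{Subgroup Tests}

A \emph{test} $\mathcal T$ consists of a finite set $\Gamma$, a ball $\Omega$ of positive radius about the identity $\id$ in the free group on $\Gamma$, and a family $\mathcal P$ of subsets of $\Omega$. Permutations $\sigma_s$, $s\in\Gamma$, of $[1:n]$ define a permutation $\sigma_w$ for each group element $w$, with $\sigma_{ww'}=\sigma_w\sigma_{w'}$. A point $v$ is \emph{accepted} if
\[
\{w\in\Omega:\sigma_wv=v\}\in\mathcal P .
\]
The \emph{value} $\val(\mathcal T)$ is the supremum, over all $n$ and $\sigma$, of the fraction of accepted points.

\begin{fact}[\cite{BCLV,BCV}]\label{fact:AL}
There is an algorithm that maps each Turing machine to a test whose value is $1$ if the machine halts, and is less than $1$ otherwise.
\end{fact}

This is the main theorem of \cite{BCV} composed with the reduction from tailored games to subgroup tests in \cite{BCLV}. There a test is a distribution on finitely many challenges, each of which inspects finitely many group elements. Take $\Omega$ to contain these elements, and let $\mathcal P$ consist of the sets that pass every challenge of positive probability. The two rejection probabilities are within a constant factor of each other, so value $1$ means the same in both conventions. We assume that some member of $\mathcal P$ contains $\id$, since otherwise the value is visibly $0$.

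\section{Results}\label{sec:results}

We begin with a coding lemma, proved in Appendix \ref{app:coding}, and the two known cases.

\begin{lemma}\label{lem:coding}
Let $\E$ be a star, and add a message of rate $R_0$ wanted by all receivers. Fix $p(u,x)$ such that either $U$ is constant or $\min_iI(U;Y_i)>0$. Then all non-negative rates with
\[
R_0\le\min_iI(U;Y_i),\qquad R_{\W_J}\le H(Y_J|U)\quad\text{for all }J\subseteq[1:K]
\]
are in the capacity region.
\end{lemma}

\begin{proposition}[\cite{Marton,Pinsker,KRV,Han}]\label{prop:known}
If $\E$ is a star, the capacity region is the set of non-negative rate tuples such that, for some $p(x)$,
\[
R_{\W_J}\le H(Y_J)\quad\text{for all }J\subseteq[1:K].
\]
If only receivers 1 and 2 are active, it is the set of non-negative rate tuples such that, for some $p(u,x)$ with $|\mathcal U|\le|\mathcal X|+2$ and for $i=1,2$,
\begin{gather*}
R_{12}\le I(U;Y_i),\qquad R_{12}+R_i\le H(Y_i),\\
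R_{12}+R_1+R_2\le I(U;Y_i)+H(Y_1,Y_2|U),
\end{gather*}
where absent messages have rate zero. In both cases the region is computable.
\end{proposition}
\begin{IEEEproof}
The second region is Han's \cite{Han}. The first is the cut-set bound, and it is achievable by Lemma \ref{lem:coding} with $U$ constant. Both are approximated by a grid search over the distributions.
\end{IEEEproof}

Our main result is that this list is complete.

\begin{theorem}\label{thm:main}
The capacity region of the deterministic BC for a message set $\E$ is computable if and only if $\E$ has no fork. If $\E$ has a fork, there are weights $\mu_S\in\{0,3,4\}$ with the following property. For no $\Delta>0$ does an algorithm exist that, given a deterministic BC, computes the maximum of $\sum_S\mu_SR_S$ over its capacity region to within $\Delta$.
\end{theorem}

\begin{remark}
When $\E$ has a fork, the theorem excludes every single-letter or finite-letter characterization by non-strict linear inequalities in rates and entropies whose auxiliary variables have computable cardinality bounds. It is a statement about the whole class of channels, whose alphabets are unbounded. It does not identify a particular small channel as hard.
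\end{remark}

Write $\overline S=[1:K]\setminus S$. In the notation of \cite{SV}, the diamond message set is $\{\overline\phi,\overline K,\overline{K-1},\overline{K-1.K}\}$, where $\phi$ is the empty set and $K-1.K$ stands for $\{K-1,K\}$.

\begin{corollary}
Let $K\ge3$. A nonempty subset of the diamond message set has a computable capacity region if and only if it contains neither $\{\overline\phi,\overline{K-1.K}\}$ nor $\{\overline\phi,\overline K,\overline{K-1}\}$.
\end{corollary}
\begin{IEEEproof}
If it contains one of these sets, $(K-1,K,1)$ is a fork. Every other subset is a star.
\end{IEEEproof}

\begin{example}
For $K=3$, exactly 29 of the 127 message sets have a computable capacity region. Up to relabeling, they are the nonempty subsets of $\{1,2,3\}$, $\{1,12,13\}$, $\{12,123\}$ and $\{1,2,12\}$. The minimal uncomputable ones are $\{1,23\}$, $\{1,123\}$, $\{12,13,23\}$ and $\{12,13,123\}$.
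\end{example}

\subsection{The Channel for Theorem \ref{thm:main}}\label{sec:channel}

Fix a test $\mathcal T$ and a positive integer $m$. Let $\mathcal C=\Gamma\cup\{\id\}$ be the set of \emph{columns}, and put
\[
k=|\mathcal C|,\qquad L=km^3,\qquad t=2^{m^2}.
\]
A \emph{payload} is a word $y\in\{0,1\}^L$, cut into $k$ \emph{fields} $y[c]$, $c\in\mathcal C$, of $m^3$ bits each. A \emph{label} is a map $\ell:\Omega\to\{0,1\}^{m^2}$. Let $\Sigma_A$ be the set of pairs (payload, label), and let $\Sigma_B=\{0,1\}^L\times\{0,1\}^m$. Fix a hash function $h:\Sigma_A\times\{0,1\}^L\to\{0,1\}^m$. We call $\alpha\in\Sigma_A$ and $(z,\eta)\in\Sigma_B$ \emph{adjacent} if $h(\alpha,z)=\eta$.

We call $h$ \emph{admissible} if the following holds for both choices of $\{U,V\}=\{A,B\}$ and every $j\in[1:k]$. Let $(u_{il})$ be a $t\times j$ array of distinct elements of $\Sigma_U$. Let $(v_{i'l})$ be a $t\times j$ array over $\Sigma_V$ with distinct entries within each column. Then at most $6t^22^{-jm}$ pairs $(i,i')$ have $u_{il}$ adjacent to $v_{i'l}$ for all $l$. This is a finite condition, and Appendix \ref{app:hash} shows that admissible $h$ exist for all large $m$.

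A \emph{row} is a tuple $(y_c,\ell_c,z_c)_{c\in\mathcal C}$ of payloads $y_c,z_c$ and labels $\ell_c$ such that
\begin{itemize}
\item[(R1)] $\ell_{\id}(\id)$ equals the first $m^2$ bits of $y_{\id}[\id]$;
\item[(R2)] $\ell_s(w)=\ell_{\id}(ws)$ whenever $s\in\Gamma$ and $w,ws\in\Omega$;
\item[(R3)] $\{w\in\Omega:\ell_{\id}(w)=\ell_{\id}(\id)\}\in\mathcal P$.
\end{itemize}
With $\alpha_c=(y_c,\ell_c)$, a row has three outputs:
\[
A=(\alpha_c)_{c},\qquad B=\big(z_c,h(\alpha_c,z_c)\big)_{c},\qquad F=\big(y_c[c],z_c[c]\big)_{c}.
\]
Thus $F$ has $2L$ bits and is a function of $(A,B)$. Define
\[
\Psi=\sup\frac1n\big[H(F^n)-2I(A^n;B^n)\big],
\]
where the supremum is over all $n$ and all distributions on $n$-tuples of rows.

The idea is as follows. Each hash value creates about $m$ bits of dependence between $A$ and $B$, so independent rows cost about $km$ bits each. Since $F$ shows a different field in each column, the same pair $(\alpha,z)$ can be used once in every column without reducing $H(F^n)$. This lowers the cost to $m$ bits per row. The pattern of reuse is a family of permutations, and the labels force it to pass the test. The rigidity theorem, proved in Appendix \ref{app:rigid}, says that no other method reaches this cost.

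\begin{theorem}\label{thm:rigid}
If $\val(\mathcal T)<1$, there is an $\epsilon>0$ such that $\Psi\le2L-(2+\epsilon)m$ for all sufficiently large $m$ and all admissible $h$.
\end{theorem}

We now build a channel $W=W(\mathcal T,m,h,N)$ from blocks of $N$ rows. Let $\mathcal A$ and $\mathcal B$ be the sets of values of $A$ and $B$. For $a\in\mathcal A^N$ with type class $T_a$, a \emph{pad} for $a$ is an integer in $[1:\lfloor|\mathcal A|^N/|T_a|\rfloor]$. Pads for $b\in\mathcal B^N$ are defined in the same way. Each type then accounts for between $|\mathcal A|^N/2$ and $|\mathcal A|^N$ padded sequences, and likewise for $\mathcal B$.

Let $D$ be a positive integer such that there are at most $2^D$ padded sequences of either kind, and let $Q=2^{3D}$. Consider the $Q^2$ points and the $Q^2$ non-vertical lines of the plane $\mathbb F_Q^2$. An input of $W$ consists of $N$ rows, pads $P_A,P_B$ for $A^N,B^N$, and a point $\xi$ on a line $\lambda$. The outputs are
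\[
Y_1=(F^N,\xi,\lambda),\qquad Y_2=(A^N,P_A,\xi),\qquad Y_3=(B^N,P_B,\lambda).
\]
Note that $Y_1$ is a function of $(Y_2,Y_3)$. The pads make all types equally useful for the common message. The point and the line will allow $Y_1$ to decode that message. Put
\[
c_0=2N\log(|\mathcal A||\mathcal B|)+9\log Q,\qquad \delta_N=2(|\mathcal A|+|\mathcal B|)\log(N+1)+1 .
\]

Given a fork $(p,q,r)$ in $\E$, let receiver $p$ observe $Y_2$, receiver $q$ observe $Y_3$, and all other receivers observe $Y_1$. Choose
\[
S_0\in\W_p\cap\W_q,\qquad S_1\in\W_r\setminus\W_q,\qquad S_2\in\W_r\setminus\W_p .
\]
Here $S_1=S_2$ is allowed, while $S_0$ differs from both. Let $C(W)$ be the maximum over the capacity region of
\begin{equation}\label{eq:weights}
4R_{S_0}+3R_{\{S_1,S_2\}} .
\end{equation}

\subsection{Proof of Achievability for Theorem \ref{thm:main}}

\begin{lemma}\label{lem:ach}
If $\val(\mathcal T)=1$ and $2^{m^2}\ge2|\Omega|$, then
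\[
C(W)\ge c_0+N(2L-2m-4)-4 .
\]
\end{lemma}
\begin{IEEEproof}
\emph{The rows.} Take permutations $\sigma$ of some $[1:n]$ with at most $n/(6L)$ points not accepted. Give each point $v$ two payloads $y^v,z^v$, and call the first $m^2$ bits of $y^v[\id]$ the name of $v$. Draw all payloads uniformly, subject to the names of $v$ and $\sigma_wv$ being different whenever $w\in\Omega$ and $\sigma_wv\ne v$. Greedy coloring gives at least $(2^{m^2}-|\Omega|)^n$ admissible assignments of names. So the payloads have joint entropy at least $n(2L-1)$.

Let $\ell^v(w)$ be the name of $\sigma_wv$. For an accepted point $v$, put $(y^{\sigma_cv},\ell^{\sigma_cv},z^{\sigma_cv})$ in column $c$ of row $v$. Conditions (R1)--(R3) hold. For the other points use one fixed row.

Now $F^n$ shows every field of every payload, except for at most $2L\cdot n/(6L)$ bits. Hence $H(F^n)\ge n(2L-4/3)$. Also $A^n$ is determined by the $y^v$, and $B^n$ by the $z^v$ and $n$ hash values. Therefore
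\begin{equation}\label{eq:honest}
3H(F^n)-2H(A^n)-2H(B^n)\ge n(2L-2m-4).
\end{equation}

\emph{The coding distribution.} Treat $n$ uses of $W$ as one letter, and take $N$ independent copies of the array above. Channel use $v$ carries row $v$ of each copy, in a uniformly random order. Each pad is obtained by modular reduction from a uniform seed whose range is divisible by every pad range. The pair $(\xi,\lambda)$ is uniform over the incident pairs. A coin of bias $\theta$ selects the point (with probability $\theta$) or the line. All these choices are independent, also across channel uses. Let $U$ consist of the orders, the seeds, the coins, and the selected points and lines.

Given their types, the padded sequences in $Y_2^n$ are independent and uniform. Their entropy is therefore at least $n(N\log|\mathcal A|-1)$, while their entropy given $U$ is $NH(A^n)$. The same holds for $Y_3^n$. The blocks in $Y_1^n$ have entropy $NH(F^n)$ given $U$. In each channel use, $H(\xi)=H(\lambda)=2\log Q$ and $H(\xi,\lambda)=3\log Q$, and
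\[
H(\xi|U)=(1-\theta)\log Q,\quad H(\lambda|U)=\theta\log Q,\quad H(\xi,\lambda|U)=\log Q .
\]
Consequently, for some $d_2,d_3\in[0,D]$ that do not depend on $\theta$,
\[
\tfrac1nI(U;Y_2^n)=d_2+(1+\theta)\log Q,\qquad \tfrac1nI(U;Y_3^n)=d_3+(2-\theta)\log Q .
\]
Since $\log Q=3D$, some $\theta\in[1/3,2/3]$ makes these equal. Their common value $R_0$ is positive and satisfies $R_0\le D+\frac32\log Q\le2\log Q\le\frac1nI(U;Y_1^n)$.

\emph{The rates.} We have $H(Y_1^n|U)\le H(Y_2^n,Y_3^n|U)$. So we can write $H(Y_1^n|U)=n(R'+R'')$ with $0\le nR'\le H(Y_2^n|U)$ and $0\le nR''\le H(Y_3^n|U)$. Apply Lemma \ref{lem:coding} to the star $\{12,13\}$. It delivers a message of rate $R_0$ to all three outputs, a message $M'$ of rate $R'$ to $Y_1$ and $Y_2$, and a message $M''$ of rate $R''$ to $Y_1$ and $Y_3$.

Use the first message as $M_{S_0}$. Use $M'$ as $M_{S_1}$ and $M''$ as $M_{S_2}$, or use $(M',M'')$ as $M_{S_1}$ if $S_1=S_2$. Give all other messages rate zero. Every demand is met, because $q\notin S_1$ and $p\notin S_2$. The value of \eqref{eq:weights} is
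\[
\tfrac1n\big[2H(Y_2^n)+2H(Y_3^n)+3H(Y_1^n|U)-2H(Y_2^n|U)-2H(Y_3^n|U)\big].
\]
Substituting the entropies above and using \eqref{eq:honest} gives the claim.
\end{IEEEproof}

\subsection{The Converse Proof for Theorem \ref{thm:main}}

Define
\[
G_n(W)=2\log|\mathcal Y_2|+2\log|\mathcal Y_3|+\frac1n\max_{p(x^n)}\big[H(Y_1^n)-2I(Y_2^n;Y_3^n)\big]
\]
and $G(W)=\sup_nG_n(W)$.

\begin{lemma}\label{lem:conv}
$C(W)\le G(W)\le c_0+N\Psi+\delta_N$.
\end{lemma}
\begin{IEEEproof}
Up to $o(n)$ terms, Fano's inequality gives
\begin{gather*}
nR_{S_0}\le n\log|\mathcal Y_i|-H(Y_i^n|M_{S_0})\quad(i=2,3),\\
nR_{\{S_1,S_2\}}\le H(Y_1^n|M_{S_0}).
\end{gather*}
Since $Y_1$ is a function of $(Y_2,Y_3)$, every input distribution satisfies
\[
3H(Y_1^n)-2H(Y_2^n)-2H(Y_3^n)\le H(Y_1^n)-2I(Y_2^n;Y_3^n).
\]
Applying this conditionally on $M_{S_0}$ gives $C(W)\le G(W)$.

For the second inequality, the chain rule bounds $H(Y_1^n)-2I(Y_2^n;Y_3^n)$ by
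\[
\big[H(\xi^n,\lambda^n)-2I(\xi^n;\lambda^n)\big]+\big[H(F^{nN}|\xi^n,\lambda^n)-2I(A^{nN};B^{nN}|\xi^n,\lambda^n)\big].
\]
The second bracket is at most $nN\Psi$. We bound the first by a standard entropy count of paths. Form a Markov chain $\xi_1^n-\lambda_1^n-\xi_2^n-\lambda_2^n$ in which each neighboring pair has the law of $(\xi^n,\lambda^n)$. Its entropy is $3H(\xi^n,\lambda^n)-H(\xi^n)-H(\lambda^n)$.

Given a point $\xi_1$ and a line $\lambda_2$, there are at most $2Q$ choices for $(\lambda_1,\xi_2)$. Indeed, $Q$ lines pass through $\xi_1$, and each one other than $\lambda_2$ meets $\lambda_2$ at most once. So the entropy of the chain is at most $H(\xi^n)+H(\lambda^n)+n\log(2Q)$. This says that the first bracket is at most $n\log(2Q)$.

Finally, $|\mathcal Y_2|\le(N+1)^{|\mathcal A|}|\mathcal A|^NQ^2$, and similarly for $\mathcal Y_3$. Adding the terms completes the proof.
\end{IEEEproof}

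\begin{lemma}\label{lem:nocomp}
For no $\Delta>0$ is there a computable rational-valued function $g$ such that
\[
C(W)-\Delta\le g(W)\le G(W)+\Delta
\]
for all the channels $W$ of Section \ref{sec:channel}.
\end{lemma}
\begin{IEEEproof}
Suppose that $g$ exists. We may take $\Delta$ to be an integer. Given a Turing machine, form its test from Fact \ref{fact:AL}. Search in parallel over all $m$ with $2^{m^2}\ge2|\Omega|$, all admissible $h$ and all $N$ for a channel with
\[
g(W)<c_0+N(2L-2m-4)-4-\Delta .
\]
If the machine halts, Lemma \ref{lem:ach} shows that there is none.

If it does not halt, Theorem \ref{thm:rigid} and Lemma \ref{lem:exist} give $m$ and $h$ with $\Psi\le2L-2m-5$. By Lemma \ref{lem:conv}, the search then succeeds at any $N>\delta_N+4+2\Delta$. Such $N$ exist because $\delta_N=O(\log N)$. The non-halting machines would thus be recursively enumerable, which is false.
\end{IEEEproof}

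Lemmas \ref{lem:conv} and \ref{lem:nocomp} show that $C(W)$ cannot be computed to within any constant. Together with Lemma \ref{lem:fork} and Proposition \ref{prop:known}, this proves Theorem \ref{thm:main}.

\section{The Inner Bound With Binning Is Not Tight}\label{sec:binning}

The inner bound of \cite[Theorem 3]{SV} is stated without cardinality bounds on its auxiliary variables. Theorem \ref{thm:main} therefore does not by itself show that it is loose. The \emph{$n$-letter extension} of the bound is obtained by applying it to $n$ channel uses and dividing the rates by $n$.

\begin{theorem}
Let $K\ge3$, $n\ge1$ and $\Delta>0$. There is a deterministic BC on which the maximum of $4R_{\overline\phi}+3R_{\overline{K-1.K}}$ over the capacity region for the diamond message set exceeds its maximum over the $n$-letter extension of \cite[Theorem 3]{SV} by more than $\Delta$.
\end{theorem}
\begin{IEEEproof}
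Use the channels $W$ with the fork $(K-1,K,1)$, $S_0=\overline\phi$ and $S_1=S_2=\overline{K-1.K}$. Write $U,V,V'$ for the auxiliary variables $U_{\overline\phi},U_{\overline K},U_{\overline{K-1}}$ of \cite{SV}. The eleventh and thirteenth inequalities of that theorem imply
\[
2R_{S_0}+R_{S_1}\le\Theta,\qquad 2R_{S_0}+2R_{S_1}\le\Theta+H(Y_1|U),
\]
where
\[
\Theta=H(Y_1|U,V,V')+I(U,V;Y_2)+I(U,V';Y_3)-I(V;V'|U).
\]
Since $H(Y_1|U,V,V')\le H(Y_2,Y_3|U,V,V')$,
\[
\Theta\le H(Y_2)+H(Y_3)-I(V,Y_2;V',Y_3|U)\le H(Y_2)+H(Y_3)-I(Y_2;Y_3|U).
\]
Adding the two rate inequalities gives $4R_{S_0}+3R_{S_1}\le G_1(W)$. In the same way, the $n$-letter extension gives at most $G_n(W)$.

For fixed $n$, the number $G_n(W)$ can be computed to within 1 by a grid search. If the theorem were false, we would have $C(W)-\Delta\le G_n(W)\le G(W)$ for all these channels. This contradicts Lemma \ref{lem:nocomp}.
\end{IEEEproof}

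\section{Conclusion}\label{sec:conc}

We have classified the message sets of the deterministic BC. The cut-set bound is the capacity region for a star, Han's region applies when only two receivers are active, and in every other case the capacity region cannot be approximated by any algorithm. The optimality of the inner bound of \cite{SV} on the combination network therefore does not extend to deterministic channels, with or without binning. Capacity theorems for a message set with a fork must use structure beyond the absence of noise. Our channels have very large alphabets, and we do not know how small a counterexample to that inner bound can be.

\appendices

\section{Proof of Lemma \ref{lem:coding}}\label{app:coding}

We use \cite[Theorem 1]{YAG}. Suppose that the components $Z_j^n$ of a memoryless source are binned independently and uniformly, and that for every nonempty set $J$ of components the sum of the binning rates is less than $H(Z_J)$. Then the expected total variation distance between the law of the bin indices and the uniform law tends to zero.

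Multiply all rates by $1-\epsilon$ and drop the messages of rate zero. In a star, each selective receiver wants exactly one message, and at most one further message $M_*$ is wanted by the full receivers alone. Take $(U^n,X^n)$ i.i.d.\ and bin as follows.
\begin{itemize}
\item Bin $U^n$ into the common message and an index $I_0$ of rate slightly above $\max_iH(U|Y_i)$. Omit this step if $U$ is constant.
\item For each selective receiver $j$, bin $(U^n,Y_j^n)$ into its message.
\item Bin $(U^n,X^n)$ into $M_*$ and an index $I_*$ of rate slightly above the maximum of $H(X|U,Y_i)$ over the full receivers $i$. Omit this step if there is no full receiver or $R_\E=0$.
\end{itemize}
The first binning has total rate less than $H(U)$. Those of a set $J$ of selective receivers have total rate less than $H(Y_J|U)$. All binnings other than the first have total rate less than $H(X|U)$, because $R_\E<H(Y_i|U)=H(X|U)-H(X|U,Y_i)$ for each full receiver $i$. So the messages and $(I_0,I_*)$ are asymptotically jointly uniform.

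Let $(I_0,I_*)$ be shared randomness, and let the encoder draw $(U^n,X^n)$ from its conditional law given all the bin indices. The resulting joint law is asymptotically that of the source. By the Slepian--Wolf theorem, every receiver recovers $U^n$ and every full receiver recovers $X^n$. Each can then compute its messages. Fixing the binnings, the shared indices and the encoder's randomness gives a deterministic code.

\section{Admissible Hash Functions}\label{app:hash}

Throughout, the test is fixed and $m$ is sufficiently large.

\begin{lemma}\label{lem:exist}
An admissible $h$ exists.
\end{lemma}
\begin{IEEEproof}
Choose $h$ uniformly. Any $d$ distinct pairs in $\Sigma_A\times\Sigma_B$ are all adjacent with probability at most $2^{-dm}$. For fixed arrays as in the definition, the $t^2j$ pairs $(u_{il},v_{i'l})$ are distinct. Put $s=6t^22^{-jm}$. The probability that at least $s$ pairs $(i,i')$ are adjacent in all $j$ positions is at most
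\[
\binom{t^2}{s}2^{-jms}\le(e/6)^s\le2^{-s}.
\]
Both alphabets have at most $2^{2L}$ elements, so there are at most $2k\,2^{4Lkt}$ choices of arrays. Since $s\ge t\,2^{m^2-km}$, the union bound finishes the proof.
\end{IEEEproof}

\begin{lemma}\label{lem:block}
Let $h$ be admissible, $\{U,V\}=\{A,B\}$ and $|C|\le k$. Let $\mu$ be a distribution on $\Sigma_U^C$ with marginals $\mu_e$. There is a set $\Bad(\mu)\subseteq\Sigma_V$ of size at most $k2^kt$ such that, for every $v\in\Sigma_V^C$,
\[
\sum_{u:\ u_e\text{ adjacent to }v_e\text{ for all }e\in C}\mu(u)\,2^{m\,d(u,v)}\le7\cdot2^k .
\]
Here $d(u,v)$ is the number of distinct values $u_e$ among the $e\in C$ with $\mu_e(u_e)\le t^{-3}$ and $v_e\notin\Bad(\mu)$.
\end{lemma}
\begin{IEEEproof}
Fix a nonempty $I\subseteq C$ and put $j=|I|$. Let $\mu^I$ be the restriction of $\mu$ to those $u$ for which the $u_e$, $e\in I$, are distinct and satisfy $\mu_e(u_e)\le t^{-3}$. Call $w\in\Sigma_V^I$ \emph{heavy} if the $u$ with $u_e$ adjacent to $w_e$ for all $e\in I$ have $\mu^I$-mass greater than $7\cdot2^{-jm}$.

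Suppose that there are $t$ heavy tuples with distinct entries in each coordinate. Then $\mu^I$ has total mass between $2^{-km}$ and $1$. Draw $t$ independent samples from its normalization and keep their coordinates in $I$. Two of the $tj$ entries coincide with probability at most $k^2t^2\cdot t^{-3}2^{km}\le2^{-km}$. By admissibility, the expected fraction of (sample, heavy tuple) pairs that are adjacent throughout $I$ is at most $6\cdot2^{-jm}+2^{-km}\le7\cdot2^{-jm}$. This contradicts heaviness.

So a maximal family of heavy tuples with distinct entries in each coordinate has fewer than $t$ members. Put all their entries into $\Bad(\mu)$, for every $I$. By maximality, each heavy tuple has an entry in $\Bad(\mu)$.

Now fix $v$. For each $u$, choose a set $I$ of $d(u,v)$ coordinates that exhibit the distinct values counted by $d(u,v)$. If $I$ is nonempty, then $v_I$ is not heavy. The terms with a given $I$ therefore sum to at most 7, and there are at most $2^k$ sets $I$.
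\end{IEEEproof}

\section{Proof of Theorem \ref{thm:rigid}}\label{app:rigid}

Suppose that the conclusion fails. Then along a sequence $m\to\infty$ there are admissible hash functions and distributions on $n=n(m)$ rows with
\[
H(F^n)-2I(A^n;B^n)\ge n(2L-2m-o(m)).
\]
Since $H(F^n)\le2Ln$,
\begin{equation}\label{eq:hyp}
I(A^n;B^n)\le(1+o(1))mn,\qquad H(F^n)\ge2Ln-O(mn).
\end{equation}
We show that $\val(\mathcal T)=1$. The symbols $O(\cdot)$ and $o(\cdot)$ denote deterministic bounds as $m\to\infty$ with the test fixed, uniform over all the subsets involved. ``With high probability'' (whp) means with probability $1-o(1)$.

\subsection{Information Densities}

Let $\Lambda=[1:n]\times\mathcal C$ be the set of \emph{slots}, in lexicographic order. Write $a=(a_e)_{e\in\Lambda}$ and $b=(b_e)_{e\in\Lambda}$ for the realized outputs, so that $a_e$ and $b_e$ are adjacent for every $e$. For a slot $e$ in column $c$, let $f^A_e$ and $f^B_e$ be field $c$ of its two payloads. Then $F^n=(f^A,f^B)$, and each half has $Ln$ bits.

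For realized values, put
\[
\imath(u|w)=-\log P(u|w),\qquad i(u;u'|w)=\imath(u|w)-\imath(u|u',w).
\]
These obey the chain rule exactly, and $i$ is symmetric. If $\nu(\cdot|w)$ is non-negative with total mass at most 1 for every $w$, then
\begin{equation}\label{eq:kraft}
\Pr\big[\imath(u|w)>-\log\nu(u|w)+s\big]\le2^{-s}.
\end{equation}
This follows by summing $P(w)P(u|w)$ over the pairs with $P(u|w)<2^{-s}\nu(u|w)$.

Put $\tau=n\sqrt m$. With $s=\tau$, any $2^{O(n)}$ bounds of this form hold simultaneously whp. Take for $\nu$, in turn, $P(u|w)$, the uniform law, and the product of the conditional marginals. Then whp, for all collections $u,u',w$ of entries of $a,b,f^A,f^B$,
\begin{equation}\label{eq:basic}
\begin{gathered}
i(u;u'|w)\ge-\tau,\qquad \imath(u|w)\le\log|\text{alphabet of }u|+\tau,\\
\imath(u|w)\le\sum\nolimits_e\imath(u_e|w)+\tau .
\end{gathered}
\end{equation}
By \eqref{eq:kraft}, the positive parts of $-i(a;b)$, $\imath(f^A)-Ln$ and $\imath(f^B)-Ln$ have expectation $O(1)$. So \eqref{eq:hyp} and Markov's inequality give, whp,
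\begin{equation}\label{eq:markov}
i(a;b)\le m^{3/2}n,\qquad \imath(f^A),\ \imath(f^B)\ge Ln-m^{3/2}n .
\end{equation}
Below, $\{U,V\}=\{A,B\}$, and $u,v$ are the corresponding arrays. The chain rule, \eqref{eq:basic} and \eqref{eq:markov} give, for all $G,S,T\subseteq\Lambda$,
\begin{equation}\label{eq:cross}
i(u_G;v_T|v_S)\le i(a;b)+3\tau=O(m^{3/2}n).
\end{equation}

Define $\rho_U(S)=\imath(u_S)/L$. This function is monotone in $S$. Moreover,
\begin{align}
\rho_U(S\cup T)+\rho_U(S\cap T)&\le\rho_U(S)+\rho_U(T)+O(n/m),\label{eq:sub}\\
\rho_U(S\cup T)&\le\rho_U(S)+|T|+O(n/m),\label{eq:lip}\\
\rho_U(S)&\ge|S|/k-O(n/m).\label{eq:dense}
\end{align}
The first two follow from \eqref{eq:basic} and $\log|\Sigma_U|=L+O(m^2)$. For the third, use $\imath(u_S)\ge\imath(f^U_S)=\imath(f^U)-\imath(f^U_{\Lambda\setminus S}|f^U_S)$ with \eqref{eq:basic} and \eqref{eq:markov}.

\subsection{The Cost of the Hash Values}

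A \emph{schedule} consists of a side $U$, a set $S\subseteq\Lambda$, and a list of disjoint nonempty blocks $C_1,C_2,\ldots\subseteq\Lambda$, each of size at most $k$. Let $C$ be the union of the blocks. Let $\mu_j$ be the conditional law of the $U$-entries of $C_j$, given $v_S$ and the $U$-entries of the earlier blocks.

A slot $e\in C_j$ is \emph{fresh} if $\imath(u_e|v_S,u_{C_1},\ldots,u_{C_{j-1}})\ge3m^2$. It is \emph{blocked} if $v_e\in\Bad(\mu_j)$. Let $d_j$ be the number of distinct values $u_e$ among the fresh unblocked slots of $C_j$, and let $T$ be the set of all blocked slots.

\begin{lemma}\label{lem:cost}
For any fixed family of $2^{O(n)}$ schedules, whp all of them satisfy
\begin{equation}\label{eq:cost}
i(u_C;v|v_S)\ge m\sum\nolimits_jd_j-O(\tau).
\end{equation}
The same holds for a single schedule with $C=\Lambda$ and $S=\emptyset$ whose blocks are chosen as a function of $v$. For any fixed family of $2^{O(mn)}$ schedules, whp all of them satisfy
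\begin{equation}\label{eq:blocked}
\imath(v_T|v_S)=O(m^2n).
\end{equation}
In particular, $|T|=O(n/m)$ if $S=\emptyset$.
\end{lemma}
\begin{IEEEproof}
Define
\[
\nu(u_C|v)=\prod_j\frac{\mu_j(u_{C_j})\,2^{md_j}}{7\cdot2^k}
\]
if $u_e$ is adjacent to $v_e$ for all $e\in C$, and $\nu(u_C|v)=0$ otherwise. Summing over the blocks in reverse order, Lemma \ref{lem:block} shows that $\nu(\cdot|v)$ has mass at most 1. This holds separately for each $v$, so the blocks may depend on $v$. Since $\prod_j\mu_j(u_{C_j})=P(u_C|v_S)$, inequality \eqref{eq:kraft} gives \eqref{eq:cost}.

For a fixed schedule, the sets $\Bad(\mu_j)$ are determined by $(u,v_S)$. For a fixed candidate set $T$, give mass $(k2^kt)^{-|T|}$ to each $v_T$ whose entries all lie in the corresponding sets. Apply \eqref{eq:kraft} with $s=m^2n$ to all schedules and all $T$. This gives $\imath(v_T|u,v_S)=O(m^2n)$ whp, and \eqref{eq:cross} gives \eqref{eq:blocked}. The last assertion follows from \eqref{eq:dense}.
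\end{IEEEproof}

Let $(U,S,G)$ denote the schedule whose blocks are the single slots of $G$ in increasing order. There are $2^{O(n)}$ of these. For a fixed $J\subseteq G$, the function
\[
\nu(u_G|v_S)=P(u_J|v_S)\prod_{e\in G\setminus J}P\big(u_e\,\big|\,v_S,(u_{e'})_{e'\in G,\,e'<e}\big)
\]
has mass at most 1. Apply \eqref{eq:kraft} for all choices, and then let $J$ be the set of fresh slots. We get $\imath(u_G|v_S)\le\imath(u_J|v_S)+O(m^2n)$. With \eqref{eq:basic}, \eqref{eq:cross}, \eqref{eq:lip} and Lemma \ref{lem:cost}, whp every schedule $(U,S,G)$ satisfies
\begin{gather}
\rho_U(G)\le\rho_U(J)+o(n)\le|J|+o(n),\label{eq:fresh}\\
i(u_G;v|v_S)\ge m(|J|-|T|)-o(mn).\label{eq:single}
\end{gather}

Let $J_0$ be the set of fresh slots of $(A,\emptyset,\Lambda)$. By \eqref{eq:dense}, \eqref{eq:fresh} and \eqref{eq:single}, whp
\[
i(a;b)\ge m|J_0|-o(mn)\ge(1-o(1))mn .
\]
The expectation of $i(a;b)$ is at most $(1+o(1))mn$, and its negative part has expectation $O(1)$. Markov's inequality therefore gives, whp,
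\begin{equation}\label{eq:sharp}
i(a;b)\le(1+o(1))mn,\qquad |J_0|=n+o(n),\qquad \rho_A(J_0)=n+o(n).
\end{equation}
In the next two subsections we fix a realization on which all these bounds hold.

\subsection{Closures}

For $S\subseteq\Lambda$, let $\cl S$ be a set $G\supseteq S$ that minimizes $\rho_A(G)-|G|/\sqrt m$. Then $\rho_A(\cl S)=\rho_A(S)+o(n)$, and
\begin{equation}\label{eq:outside}
\imath(a_T|a_{\cl S})\ge L|T|/\sqrt m\qquad\text{for all }T\subseteq\Lambda\setminus\cl S .
\end{equation}
Put $G=\cl S$. By \eqref{eq:fresh} and \eqref{eq:single}, the schedule $(A,\emptyset,G)$ gives
\[
i(a_G;b)\ge m\rho_A(G)-o(mn).
\]
The schedule $(B,G,\Lambda\setminus G)$ has $O(n/\sqrt m)$ blocked slots, by \eqref{eq:blocked} and \eqref{eq:outside}. So it gives
\[
i(b_{\Lambda\setminus G};a|a_G)\ge m\rho_B(\Lambda\setminus G)-o(mn).
\]
The two left sides sum to at most $i(a;b)+\tau$. By \eqref{eq:sharp} we obtain the central inequality
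\[
\rho_A(G)+\rho_B(\Lambda\setminus G)\le n+o(n).
\]
The lower bounds \eqref{eq:dense} for these two terms add up to $n-o(n)$, so both are tight. Thus, for every $S$,
\begin{equation}\label{eq:tight}
\rho_A(S)=|\cl S|/k+o(n),\qquad \rho_B(\Lambda\setminus\cl S)=|\Lambda\setminus\cl S|/k+o(n).
\end{equation}

Define the \emph{excess} $x_U(S)=\rho_U(S)-|S|/k$. By \eqref{eq:tight}, $|\cl S\setminus S|=kx_A(S)+o(n)$. Then \eqref{eq:tight} and \eqref{eq:lip} give the case $U=A$ of
\begin{equation}\label{eq:transfer}
x_V(\Lambda\setminus S)\le kx_U(S)+o(n).
\end{equation}
The case $U=B$ follows by exchanging the two sides in this subsection.

\subsection{A Partition of the Slots}

By \eqref{eq:lip} and \eqref{eq:sharp}, every $S\subseteq J_0$ has $\rho_A(S)=|S|+o(n)$. Hence $|\cl S|=k|S|+o(n)$. If $S,S'\subseteq J_0$ are disjoint, \eqref{eq:sub} gives
\[
\rho_A(\cl S\cap\cl S')\le|S|+|S'|-\rho_A(S\cup S')+o(n)=o(n),
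\]
so $|\cl S\cap\cl S'|=o(n)$ by \eqref{eq:dense}. It follows that for every partition of $J_0$ into three possibly empty parts, all but $o(n)$ slots lie in the closure of exactly one part.

For $S\subseteq J_0$, let $\varphi_e(S)$ be the indicator of $e\in\cl S$. For disjoint $S,S'$ with $S''=J_0\setminus(S\cup S')$, compare the partitions $(S,S',S'')$ and $(S\cup S',\emptyset,S'')$. This gives $\varphi_e(S\cup S')=\varphi_e(S)+\varphi_e(S')$ for all but $o(n)$ slots $e$. For arbitrary $S,S'$, splitting into $S\cap S'$, $S\setminus S'$ and $S'\setminus S$ now gives
\begin{equation}\label{eq:xor}
\varphi_e(S\triangle S')=\varphi_e(S)\oplus\varphi_e(S')\qquad\text{for all but }o(n)\text{ slots }e .
\end{equation}

A Boolean function that violates this identity on a fraction $\epsilon$ of all pairs $(S,S')$ differs from some parity function on at most a fraction $\epsilon$ of its inputs \cite{BLR,BCHKS}. So there are sets $I_e\subseteq J_0$ such that
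\begin{equation}\label{eq:parity}
\varphi_e(S)=|S\cap I_e|\bmod2
\end{equation}
for all but an $o(1)$ fraction of the pairs $(e,S)$. Write a given $S$ as $S'\triangle(S\triangle S')$ with $S'$ uniform, and use \eqref{eq:xor}. This shows that for \emph{every} $S$, equation \eqref{eq:parity} holds for all but $o(n)$ slots.

Now split $J_0$ into three parts uniformly at random. For a uniform slot $e$, with probability $1-o(1)$ exactly one part meets $I_e$ in an odd number of elements. This is impossible if $|I_e|$ is even. If $|I_e|$ is odd and at least 3, all three intersections are odd with probability at least $1/27$: wherever the other elements of $I_e$ lie, three given elements can be placed to achieve this. So all but $o(n)$ of the sets $I_e$ are singletons. We obtain a map $\pi:\Lambda\to J_0$ with
\[
|\cl S\,\triangle\,\pi^{-1}(S)|=o(n)\qquad\text{for every }S\subseteq J_0 .
\]

In particular, $|\pi^{-1}(S)|=k|S|+o(n)$. Apply this to the set of points whose fibers are larger than $k$, and to the set whose fibers are smaller. It follows that all but $o(n)$ slots lie in fibers of size exactly $k$. Regroup the remaining slots into sets of size $k$.

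Call a partition of $\Lambda$ into $n$ classes of size $k$ a \emph{frame}. For a frame $\Pi$, let $x_U(\Pi)$ be the maximum of $x_U(G)$ over the unions $G$ of its classes. In the frame just constructed, each union of classes differs from some closure in $o(n)$ slots. So by \eqref{eq:lip} and \eqref{eq:tight}, this frame has $x_A(\Pi)=o(n)$.

\subsection{Most Classes Are Constant}

Let $\Pi(a)$ be a frame that minimizes $x_A$. It is a function of $a$ alone. By the previous subsection and \eqref{eq:transfer}, there is a $\gamma=o(1)$ such that whp $x_B(\Pi(a))\le\gamma n$. Call a frame \emph{good for $b$} if it satisfies this bound. We first reduce to a short list of frames.

For all $b$ outside a set of probability $o(1)$, the event
\[
\{\Pi(a)\text{ is good for }b\text{ and }i(a;b)\le2mn\}
\]
has conditional probability at least $1/2$ given $b$. On this event $P(a)\ge2^{-2mn}P(a|b)$. So for an independent copy $a'$ of $a$, the frame $\Pi(a')$ is good for $b$ with probability at least $2^{-2mn-1}$.

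Form a list of $2^{3mn}$ frames from independent copies, and order the classes of each entry independently and uniformly. Let $\Pi_b$ be the first entry that is good for $b$, or the first entry if there is none. Whp a good entry exists, and then $x_A(\Pi_b)=o(n)$ by \eqref{eq:transfer}. We regard each entry as a schedule with $U=A$ and $S=\emptyset$.

For a union $G$ of classes of $\Pi_b$, let $T_G=\{e\notin G:\imath(a_e|a_G)<3m^2\}$. By \eqref{eq:basic},
\[
\rho_A(G\cup T_G)\le\rho_A(G)+o(n)\le|G|/k+o(n).
\]
So \eqref{eq:dense} gives $|T_G|\le\gamma'n$ for some $\gamma'=o(1)$. The order of $\Pi_b$ is independent of $(a,b)$ and of the frames. Given the earlier classes, the $j$th class is uniform among the $n-j+1$ remaining ones. The expected number of slots that are not fresh is therefore at most
\[
\sum_{j=1}^n\min\Big\{k,\frac{\gamma'n}{n-j+1}\Big\}\le(k+1)\sqrt{\gamma'}\,n .
\]
We can thus fix the list so that, whp over $(a,b)$, the schedule $\Pi_b$ has only $o(n)$ slots that are not fresh.

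By Lemma \ref{lem:cost}, whp every schedule in the list has $o(n)$ blocked slots. By the same lemma, whp \eqref{eq:cost} holds for $\Pi_b$, which is a function of $b$. Hence
\[
i(a;b)\ge m\sum_{C\in\Pi_b}\big|\{a_e:e\in C\}\big|-o(mn).
\]
There are $n$ classes. Comparing with \eqref{eq:sharp}, we conclude that whp \emph{$a$ is constant on all but $o(n)$ classes of $\Pi_b$}.

\subsection{The Permutations}

From now on $v$ denotes a row index. Call a class \emph{proper} if it has the form $\{(v_c,c):c\in\mathcal C\}$. For each frame $\Pi$ in the list and each $s\in\Gamma$, set $\sigma_s(v_s)=v_{\id}$ for every proper class. This is a partial injection, and we extend it arbitrarily to a permutation of $[1:n]$.

Associate with $\Pi$ a graph on $\Lambda$. Join two slots if they lie in the same class and the same column. Also join $(v,\id)$ to $(\sigma_wv,\id)$ whenever $w\in\Omega$ and $\sigma_wv\ne v$. The degrees are at most $k+|\Omega|$. The \emph{name} of a slot $e$ is the string of the first $m^2$ bits of $f^A_e$.

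We claim that whp, for every frame in the list, at most $nm^{-1/4}$ edges join slots with equal names. Otherwise these edges contain a matching of size at least $\kappa nm^{-1/4}$, where $\kappa>0$ depends only on the test. There are $2^{3mn+O(n)}$ choices of the frame and the matching. So at most
\[
2^{Ln-\kappa nm^{7/4}+O(mn)}
\]
values of $f^A$ violate the claim. Each value that satisfies \eqref{eq:markov} has probability at most $2^{-Ln+m^{3/2}n}$. This proves the claim.

Fix a realization on which all the events above hold, and let $\sigma$ be the permutations of $\Pi_b$. A constant class that is not proper contains two slots in the same column, and these have equal names. So all but $o(n)$ classes are both constant and proper. Write $\ell_{v,c}$ for the label in slot $(v,c)$. Then $\ell_{v,s}=\ell_{\sigma_sv,\id}$ for all but $o(n)$ pairs $(v,s)$. By (R2), whenever $s\in\Gamma$ and $w,ws\in\Omega$,
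\[
\ell_{v,\id}(ws)=\ell_{\sigma_sv,\id}(w)\qquad\text{for all but }o(n)\text{ points }v .
\]
Substituting $\sigma_s^{-1}v$ for $v$ and $ws^{-1}$ for $w$ gives the same identity with $s^{-1}$ in place of $s$. By induction on word length and (R1), for all but $o(n)$ points $v$,
\[
\ell_{v,\id}(w)\text{ is the name of }(\sigma_wv,\id)\qquad\text{for every }w\in\Omega .
\]
By the claim, for all but $o(n)$ points $v$ we then have
\[
\{w\in\Omega:\sigma_wv=v\}=\{w\in\Omega:\ell_{v,\id}(w)=\ell_{v,\id}(\id)\}.
\]
The right side belongs to $\mathcal P$ by (R3). So a fraction $1-o(1)$ of the points is accepted, and $\val(\mathcal T)=1$. This proves Theorem \ref{thm:rigid}.

\end{document}
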